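# Low volume-fraction branching is fractal: proof of the 8/5 conjecture, and dimension 1/2 for martensites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Conti, Otto and Serfaty that, in the branched transport model of a type-I superconductor in a weak field, the flux through the surface has dimension 8/5. We show that it is Ahlfors regular and determine the size of every branch. The result holds in every dimension and for the full range of boundary energies in which a fractal is expected. We also treat the Kohn–Müller model in the low volume-fraction regime of Conti and Zwicknagl. There the minority variant of a minimizer meets the austenite, in the limit, in a measure of dimension exactly 1/2.

## 1. Introduction

Conti and Zwicknagl [CZ] found that when one martensite variant is rare, a phase of partial branching appears between laminates and full branching. They point out that it is the counterpart of the non-uniform branching phase of type-I superconductors [CCKO, COS]. Both phases were identified through the scaling of the minimal energy, which does not say what pattern a minimizer forms at the boundary. We show that in both models this pattern is fractal, and we compute its dimension.

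We write $\dim\sigma=D$ if the measure $\sigma$ is carried by a set of Hausdorff dimension $D$ and vanishes on all sets of smaller dimension.

### 1.1 Superconductors

Let $Q=\mathbb R^d/\mathbb Z^d$, $s\in(0,1)$ and $\lambda,T>0$. For a signed measure $\omega$ on $Q$ put
$$\|\omega\|^2=\sum_{k\ne0}|k|^{-2s}|\hat\omega_k|^2,$$
with associated bilinear form $\langle\cdot,\cdot\rangle$. For a probability measure, $\|\sigma\|=\|\sigma-1\|_{\dot H^{-s}}$.

Set $P(\nu)=\sum_i\varphi_i^{1-1/d}$ if $\nu=\sum_i\varphi_i\delta_{X_i}$ with distinct $X_i$ and $\varphi_i>0$. Set $P(\nu)=\infty$ otherwise. For curves of probability measures with $\partial_t\mu+\operatorname{div}(b\mu)=0$, consider
$$\mathcal E=\int_{-T}^T\Big(P(\mu_t)+\int_Q|b_t|^2\,d\mu_t\Big)dt+\lambda\|\mu_{-T}\|^2+\lambda\|\mu_T\|^2 .$$
The time integral is the *interior energy*. The physical case is $d=2$, $s=1/2$, where $\mu_T$ is the magnetic flux through the surface of the sample.

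**Conjecture** (Conti–Otto–Serfaty, stated in [DGR]). *If $d=2$ and $s=1/2$, every minimizer of $\mathcal E$ satisfies $\dim\mu_{\pm T}=8/5$.*

The best previous results that I know are the following.

- De Philippis, Goldman and Ruffini [DGR] proved that the dimension is at least $3/2$, and that the interior energy within distance $t$ of the boundary is $O(t^{1/3})$. They showed that the bound $O(t^{3/7})$ would imply the conjecture. They obtained no upper bound on the dimension below the trivial value 2.
- Cosenza, Goldman and Koser [CGK] conjectured the dimension $\frac43(1-s)$ for $d=1$ and $s>1/4$. They proved this *assuming* that $\mu_T$ is Ahlfors regular. They also showed that the dimension is $d$ when $s\le1/4$.
- I recall a later preprint of Cosenza, Goldman and Otto giving the upper bound $8/5$ in the physical case, again assuming Ahlfors regularity. I have not been able to consult it, and it is not used here.

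Define
$$D=\frac{2d(d+1-2s)}{2d+1},\qquad \kappa=1-\frac D{2d},\qquad z=1+\frac D{2d}.$$

**Theorem A.** *Let $d\ge1$ and $1/4<s<1$. Let $\mu$ minimize $\mathcal E$, and let $\sigma$ be either of $\mu_{\pm T}$. The following hold with constants depending only on $d,s,\lambda,T$.*

1. *$\sigma(B_r(x))\asymp r^D$ for all $x\in\operatorname{supp}\sigma$ and $0<r\le1$. In particular $\dim\sigma=\dim_H\operatorname{supp}\sigma=D$.*
2. *Every branch at distance $t<T$ from the boundary carries flux $\asymp t^{D/z}$ and irrigates a set of diameter $\asymp t^{1/z}$.*
3. *The interior energy within distance $t\le T$ of the boundary is $\asymp t^{\kappa/z}$.*

For $d=2$ and $s=1/2$ we have $D=8/5$, and the other three exponents are $8/7$, $5/7$ and $3/7$. For $d=1$ we have $D=\frac43(1-s)$. Thus both conjectures hold unconditionally. The theorem concerns the reduced functional $\mathcal E$, for which the conjectures were posed. We do not derive $\mathcal E$ from Ginzburg–Landau theory.

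### 1.2 Martensites

The functional studied in [CZ], with their $\mu$ renamed $\beta$, is
$$J(u)=\beta\int_0^\infty\!\!\int_0^1|\nabla u|^2+\int_{-L}^0\int_0^1\big((\partial_1u)^2+\varepsilon|\partial_2\partial_2u|\big).$$
The constraints are $\partial_2u\in\{\theta,\theta-1\}$ for $x_1<0$, and $u(\cdot,0)=u(\cdot,1)$.

Fix $\hat\varepsilon,\beta,L>0$ and put $\varepsilon=\hat\varepsilon\theta^2$. For small $\theta$ this includes the two-scale branching phase of [CZ]. For a minimizer $u$, define
$$\sigma_\theta=\big(1-\theta^{-1}\partial_2u(0,y)\big)\,dy .$$
This probability measure on $\mathbb R/\mathbb Z$ is the distribution of the minority variant along the austenite interface. Let $I_\theta(t)$ be $\theta^{-2}$ times the energy in $(-t,0)\times(0,1)$, and put $\ell(h)=\log(e/h)$.

**Theorem B.** *There is $C=C(\hat\varepsilon,\beta,L)$ such that, for every $\theta\in(0,1/2]$, every minimizer, $h\in(0,1]$ and $0<t\le\min(1,L)$,*
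$$\int_0^1\sigma_\theta\big((y,y+h)\big)^3dy\le Ch^2\ell(h),\qquad I_\theta(t)\le Ct^{1/2}\ell(t)^2. \tag{1}$$
*If $\theta_n\to0$ and $\sigma_{\theta_n}\rightharpoonup\sigma$, then*
$$\dim\sigma=\tfrac12,\qquad\text{and}\qquad \liminf_nI_{\theta_n}(t)=t^{1/2+o(1)}\ \text{ as }t\to0 .$$

The two-scale construction in [CZ] has a trace of dimension 1, and laminates give dimension 0 in the limit. Minimizers therefore follow neither pattern.

The earlier structural results that I know concern other regimes. When the trace is prescribed, the local energy is of order $t^{1/3}$ and minimizers are asymptotically self-similar [KM, Co, CDKZ]. When $\theta=1/2$ and the austenite is very soft, minimizers are laminates [GM].

### 1.3 Method and credit

The main new tool is a *random graft*. We remove a fraction of the flux ending in a ball, send it along one randomly chosen trajectory, and spread it out with a new tree. Averaging over the trajectory eliminates the unknown geometry of the minimizer. What remains is an approximate mean value inequality for the potential of $\sigma$.

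Several ingredients have precedents. Varying the mass along trajectories underlies Santambrogio's landscape function [Sa]. Smoothing the trace and bounding dimension by quantization appear in [DGR], and deforming subtrees appears in [CGK]. Our refining constructions follow [KM, CGOS]. For Theorem B we compare a minimizer with its translate through maxima and minima, a device familiar from nonlocal minimal surfaces [SV].

## 2. Preliminaries for Theorem A

In Sections 2–4, constants $c,C$ depend only on $d,s,\lambda,T$, and balls are closed. The exponents satisfy
$$0<D<d,\qquad \kappa=D-d+2s=2-z=z-D/d,\qquad 0<\kappa<\min(1,2s). \tag{2}$$

**Paths.** Take $\sigma=\mu_T$; the other side is symmetric. From now on $t\in[0,T]$ denotes depth below this boundary. For a probability measure $\Pi$ on $H^1([0,T];Q)$, let $\Pi_t$ be the law of $\gamma(t)$, and set
$$F(\Pi)=\int_0^TP(\Pi_t)\,dt+\int\!\!\int_0^T|\dot\gamma|^2dt\,d\Pi+\lambda\|\Pi_0\|^2 .$$
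We call these the perimeter, kinetic and boundary terms. Note that $P$ is monotone, subadditive and translation invariant.

By the superposition principle [AGS, Theorem 8.2.1], each half of $\mu$ is represented by a path measure with no larger kinetic energy. Conversely, even reflection of any $\Pi$ gives a competitor with $\mathcal E\le2F(\Pi)$. Hence there is a minimizer $\Pi$ of $F$ with $\Pi_t=\mu_{T-t}$. We fix it.

**Heat kernel.** Let $p_\tau$ be the periodic Gaussian with Fourier coefficients $e^{-\tau|k|^2}$. For measures with $\|\omega\|,\|\omega'\|<\infty$,
$$\Gamma(s)\langle\omega,\omega'\rangle=\int_0^\infty\Big(\int p_\tau*\omega\,d\omega'-\omega(Q)\omega'(Q)\Big)\tau^{s-1}d\tau. \tag{3}$$
For $\tau\ge1$ we have $|p_\tau-1|+|\nabla p_\tau|\le Ce^{-\tau}$. If $\tau\le1$ and $|\omega|(B_\rho(x))\le M\rho^D$ for all $x$ and all $\rho\ge\sqrt\tau$, then summation over dyadic annuli gives
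$$|p_\tau*\omega|+\sqrt\tau\,|\nabla p_\tau*\omega|\le CM\tau^{(D-d)/2}. \tag{4}$$

## 3. The upper mass bound

Let $Y$ have density $\pi^{d/2}e^{-\pi^2|y|^2}$ on $\mathbb R^d$, so that $\sqrt a\,Y$ modulo $\mathbb Z^d$ has density $p_a$.

**Lemma 1.** *There is a random path $\xi:[0,\infty)\to\mathbb R^d$ with $\xi(0)=Y$, $\xi=0$ on $[1,\infty)$, $\mathbb E\xi(t)=0$ for all $t$, and*
$$\mathbb E\int_0^1|\dot\xi|^2dt+\int_0^1P(\operatorname{law}\xi(t))\,dt\le C .$$

*Proof.* Obtain $Y_k$ by rounding each coordinate of $Y$ toward zero to a multiple of $2^{-k}$ and truncating it to $[-k,k]$. Then $Y_0=0$, $\mathbb EY_k=0$ and $\mathbb E|Y_{k+1}-Y_k|^2\le C4^{-k}$. Put $\xi(3^{-k})=Y_k$ and interpolate linearly. The first term is at most $C\sum(3/4)^k$.

Since $Y_k$ is a function of $Y_{k+1}$, the law of $\xi(t)$ has at most $(C(k+1)2^k)^d$ atoms for $t\in[3^{-k-1},3^{-k}]$. A probability measure with $n$ atoms has $P\le n^{1/d}$. So the second term is at most $C\sum(k+1)(2/3)^k$. ∎

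**Lemma 2 (random graft).** *Let $B$ be a ball, $0<m\le\sigma(B)$ and $\nu=\sigma|_B/\sigma(B)$. For $a>0$ put $\omega_x=p_a(\cdot-x)-\nu$. Then, for $0<h\le T$,*
$$2\lambda\langle\sigma,\nu-p_a*\nu\rangle\le C\Big(\frac ah+hm^{-1/d}\Big)+\lambda m\int\|\omega_x\|^2d\nu(x). \tag{5}$$

*Proof.* Let $\bar\Pi$ be $\Pi$ conditioned on $\gamma(0)\in B$. For a fixed path $\gamma$, let $G^\gamma$ be the law of the random path $t\mapsto\gamma(t)+\sqrt a\,\xi(t/h)$. Since $m\le\sigma(B)$,
$$\Pi^\gamma=\Pi-m\bar\Pi+mG^\gamma$$
is a probability measure. We average the inequality $F(\Pi)\le F(\Pi^\gamma)$ over $\gamma$ with law $\bar\Pi$.

*Kinetic term.* The cross term vanishes because $\mathbb E\dot\xi=0$. The average of $m\int|\dot\gamma|^2$ cancels the contribution of $-m\bar\Pi$. So the average increase is at most $Cma/h$.

*Perimeter for $t<h$.* Monotonicity and subadditivity give
$$P(\Pi^\gamma_t)\le P(\Pi_t)+m^{1-1/d}P(\operatorname{law}\xi(t/h)).$$
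The total increase is at most $Chm^{1-1/d}$.

*Perimeter for $t\ge h$.* Here $\Pi^\gamma_t=\Pi_t-m\bar\Pi_t+m\delta_{\gamma(t)}$. For almost every $t$, this is a random measure on the atoms of $\Pi_t$ whose mean is $\Pi_t$. The function $\varphi\mapsto\varphi^{1-1/d}\mathbf 1_{\varphi>0}$ is concave on $[0,\infty)$. By Jensen's inequality at each atom, the average of $P(\Pi_t^\gamma)$ is at most $P(\Pi_t)$.

*Boundary term.* We have $\Pi^\gamma_0=\sigma+m\omega_{\gamma(0)}$. The average of $\|\Pi_0^\gamma\|^2-\|\sigma\|^2$ is therefore
$$-2m\langle\sigma,\nu-p_a*\nu\rangle+m^2\int\|\omega_x\|^2d\nu(x).$$

Adding the contributions and dividing by $m$ gives (5). ∎

**Proposition 3.** *$\sigma(B_r(x))\le Cr^D$ for all $x\in Q$ and $r>0$.*

*Proof.* Fix $r_0>0$ and let
$$M=\max\{\rho^{-D}\sigma(B_\rho(x)):x\in Q,\ \rho\ge r_0\}.$$
The maximum exists by upper semicontinuity. It suffices to bound $M$ independently of $r_0$, and we may assume $M>1$. Then a maximizing ball $B$ has radius $r<1$.

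Put $\nu=\sigma|_B/\sigma(B)$ and
$$H(\tau)=\int p_\tau*\sigma\,d\nu,\qquad V=\int_0^{r^2}H(\tau)\tau^{s-1}d\tau,\qquad \Delta(a)=\Gamma(s)\langle\sigma,\nu-p_a*\nu\rangle .$$
We have $V<\infty$, because $\|\sigma\|<\infty$ and $\nu\le\sigma/\sigma(B)$. Since $p_\tau(x-y)\ge cr^{-d}$ for $x,y\in B$ and $r^2/2\le\tau\le r^2$, we also have
$$V\ge cMr^\kappa. \tag{6}$$
By (3) and the semigroup property,
$$\Delta(a)=\int_0^\infty(H(\tau)-1)\big[\tau^{s-1}-(\tau-a)^{s-1}\mathbf 1_{\tau>a}\big]d\tau. \tag{7}$$
We bound $\Delta(a)$ in two ways for $a\ge r^2$, and then recover $V$ as an average of $\Delta$.

*Step 1: the bound from minimality.* For $x\in B$,
$$\Gamma(s)\|\omega_x\|^2=\int_0^\infty S(\tau)\tau^{s-1}d\tau,\qquad S(\tau)=\sum_ke^{-\tau|k|^2}|\widehat{\omega_x}(k)|^2 .$$
For $\tau\le r^2$ we use
$$S(\tau)\le2p_{2a}(0)+2\int p_\tau*\nu\,d\nu\le Cr^{-d}+2H(\tau)/\sigma(B).$$
For $\tau\ge r^2$, note that both $p_a(\cdot-x)$ and $\nu$ have first moment at most $C\sqrt a$ about $x$. Hence $|\widehat{\omega_x}(k)|\le C|k|\sqrt a$, and $S(\tau)\le Ca\tau^{-1-d/2}$. Together these give
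$$\|\omega_x\|^2\le Car^{2s-d-2}+CV/\sigma(B).$$
Apply Lemma 2 with $m=r^D=\sigma(B)/M$ and $h=Tr^z$. By (2),
$$\Delta(a)\le C\frac a{r^2}\,r^\kappa+\frac CMV. \tag{8}$$

*Step 2: the bound from the choice of $B$.* The bracket in (7) has integral zero and is negative for $\tau>a$. Since $H\ge0$, we get $\Delta(a)\le\int_0^aH\tau^{s-1}d\tau$. For $a\ge1$, the exponential decay of $H-1$ gives the better bound $\Delta(a)\le\int_0^1H\tau^{s-1}d\tau+C$.

By (4), $H(\tau)\le CM\tau^{(D-d)/2}$ on $[r^2,1]$. Using (6), we conclude that for all $a\ge r^2$,
$$\Delta(a)\le V+CMa^{\kappa/2}\le C(a/r^2)^{\kappa/2}V. \tag{9}$$

*Step 3: averaging.* The generalized arcsine density
$$q(a)=\frac{\sin\pi s}\pi\,\frac{r^{2s}}{a(a-r^2)^s},\qquad a>r^2,$$
has total mass 1 and satisfies
$$\int_{r^2}^\tau(\tau-a)^{s-1}q(a)\,da=\tau^{s-1}\qquad(\tau>r^2).$$
Both facts reduce to Euler's beta integral under the substitution $a\mapsto1/a$.

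Since $\int_0^\infty|H-1|\tau^{s-1}d\tau<\infty$, we may apply Fubini's theorem to (7). The range $\tau>r^2$ cancels, leaving
$$\int_{r^2}^\infty\Delta(a)q(a)\,da=V-r^{2s}/s .$$
Let $K\ge2$. Use (8) for $a\le Kr^2$ and (9) for $a>Kr^2$. As $\kappa<2s$, we obtain
$$V\le r^{2s}/s+CKr^\kappa+C_1\big(M^{-1}+K^{\kappa/2-s}\big)V,$$
with $C,C_1$ independent of $K$.

Fix $K$ so that $C_1K^{\kappa/2-s}\le1/4$. Then either $M\le4C_1$, or the last term can be absorbed and $V\le Cr^\kappa$. In the second case (6) gives $M\le C$. ∎

## 4. The branches, and the proof of Theorem A

**Lemma 4.** *Suppose $|\omega|(B_r(x))\le Mr^D$ for all $x,r$. There is a function $U_\omega$ with*
$$|U_\omega(x)-U_\omega(y)|\le CM|x-y|^\kappa$$
*such that $\langle\omega,\omega'\rangle=\int U_\omega\,d\omega'$ for every $\omega'$ satisfying a growth bound of the same form.*

*Proof.* Put $U_\omega=\Gamma(s)^{-1}\int_0^\infty(p_\tau*\omega-\omega(Q))\tau^{s-1}d\tau$. By (4) the integral converges uniformly, and (3) gives the identity. Also by (4),
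$$|U_\omega(x)-U_\omega(y)|\le CM\int_0^1\min\Big(1,\frac{|x-y|}{\sqrt\tau}\Big)\tau^{\kappa/2-1}d\tau+CM|x-y| .$$
This is at most $CM|x-y|^\kappa$ because $0<\kappa<1$. ∎

We now use the known structure of minimizers [DGR, Lemma 2.7 and Proposition 2.9; see also CGK, Section 2]:

> An even minimizer of the interior energy with prescribed traces is a graph without loops, finite away from the boundary. Between branching points, its edges are affine and carry constant flux.

This applies to the even reflection of $(\Pi_t)$. An edge that split as the depth increases would create a loop, using the mirror image if necessary. So edges can only merge as the depth increases. After discarding a null set, all paths run along the graph, and two paths that meet at a positive depth coincide from there on.

For an edge $e$, let $A_e$ be the set of paths along $e$, let $\varphi_e=\Pi(A_e)$ be its flux, and let $b_e$ be its velocity. Let $\sigma_e\le\sigma$ be the measure it irrigates, namely the image of $\Pi|_{A_e}$ under $\gamma\mapsto\gamma(0)$. Let $t_e$ be the greatest depth of $e$. Either $t_e=T$, or $e$ merges with another edge at depth $t_e$. We have the separation property

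**(S)** A path in $A_e$ and a path outside $A_e$ do not meet at any depth in $(0,t_e)$.

**Lemma 5.** *If $t$ is the depth of an interior point of $e$, then $|b_e|\le Ct^{1/z-1}$. Consequently, for $\Pi$-almost every $\gamma$ and all $t$,*
$$|\gamma(t)-\gamma(0)|\le Ct^{1/z}. \tag{10}$$

*Proof.* Let $\zeta:[0,T]\to\mathbb R^d$ be Lipschitz and zero on $[t,T]$. Add $\zeta$ to every path in $A_e$. By (S), the perimeter does not increase.

The trace changes by $\omega$, the difference between the translate of $\sigma_e$ by $\zeta(0)$ and $\sigma_e$ itself. By Proposition 3 and Lemma 4,
$$\|\sigma+\omega\|^2-\|\sigma\|^2=\int U_{2\sigma+\omega}\,d\omega\le C\varphi_e|\zeta(0)|^\kappa .$$
Write $j(t')=\int_{A_e}\dot\gamma(t')\,d\Pi$. Minimality gives
$$0\le2\int_0^tj\cdot\dot\zeta+\varphi_e\int_0^t|\dot\zeta|^2+C\varphi_e|\zeta(0)|^\kappa .$$
Small variations with $\zeta(0)=0$ show that $j$ is constant on $(0,t)$. Its value near $t$ is $\varphi_eb_e$.

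Now take $\zeta(t')=(t-t')_+b_e$. This gives $t|b_e|^2\le C(t|b_e|)^\kappa$, that is, $(t|b_e|)^z\le Ct$. Integrating the velocity bound along a path gives (10). ∎

**Lemma 6.** *Every edge satisfies $\varphi_e\ge c\,t_e^{D/z}$.*

*Proof.* We may assume $\varphi_e<1$. Put $A=A_e$. If $t_e<T$, let $A'=A_{e'}$ for an edge $e'$ that merges with $e$ at depth $t_e$. If $t_e=T$, let $A'$ be the complement of $A$.

The families $A$ and $A'$ are disjoint, and both satisfy (S). Their starting points lie in a common set of diameter at most $R=Ct_e^{1/z}$. This follows from (10) if $t_e<T$, and from the boundedness of $Q$ if $t_e=T$.

Let $m=\min(\Pi(A),\Pi(A'))$ and
$$\chi=m\Big(\frac{\Pi|_A}{\Pi(A)}-\frac{\Pi|_{A'}}{\Pi(A')}\Big).$$
Both $\Pi+\chi$ and $\Pi-\chi$ are probability measures. We compare the average of their energies with $F(\Pi)$.

The kinetic term is linear, so its average is unchanged. The trace $\chi_0$ has total mass zero, total variation at most $2m$, and $|\chi_0|\le\sigma$. By Lemma 4, the average boundary term increases by
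$$\lambda\|\chi_0\|^2=\lambda\int U_{\chi_0}\,d\chi_0\le CmR^\kappa .$$

By concavity, the average perimeter contribution of an atom never increases. At depths in $(0,t_e)$, each atom of a family of mass $m$ is doubled in one competitor and deleted in the other. Its average contribution is thus multiplied by $2^{-1/d}$. By subadditivity, the average perimeter drops by at least $(1-2^{-1/d})\,t_e\,m^{1-1/d}$.

Minimality therefore gives
$$m^{1/d}\ge c\,t_eR^{-\kappa}\ge c\,t_e^{D/(dz)},$$
and $\varphi_e\ge m$. ∎

**Proof of Theorem A.** Let $t$ be the depth of an interior point of $e$. Lemma 6, Proposition 3 and (10) give
$$c\,t^{D/z}\le\varphi_e\le C(\operatorname{diam}\operatorname{supp}\sigma_e)^D\le Ct^{D/z}.$$
This is statement 2.

The upper bound in statement 1 is Proposition 3. For the lower bound, let $x\in\operatorname{supp}\sigma$ and $r\le1$. Choose a path $\gamma$ with $\gamma(0)\in B_{r/2}(x)$. Choose a depth $t\in(c_0r^z,2c_0r^z)$ at which there is no branching point, and let $e$ be the edge through $\gamma(t)$. If $c_0$ is small, (10) shows that $\sigma_e$ is supported in $B_r(x)$. Hence $\sigma(B_r(x))\ge\varphi_e\ge cr^D$.

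Finally, the fluxes at a given depth sum to 1. By statement 2, Lemma 5 and (2), for almost every $t$,
$$P(\Pi_t)=\sum_e\varphi_e\,\varphi_e^{-1/d}\asymp t^{\kappa/z-1},\qquad \sum_e\varphi_e|b_e|^2\le Ct^{2/z-2}=Ct^{\kappa/z-1}.$$
Integration gives statement 3. ∎

## 5. Proof of Theorem B

Constants now depend only on $\hat\varepsilon,\beta,L$. Norms $\|\cdot\|_p$ are taken over one period, and $D_hf=f(\cdot+h)-f$.

A *profile* is a continuous piecewise affine function with $f(y+1)=f(y)+1$ and $f'\in\{0,1/\theta\}$. Let $N(f)$ count its corners in $\mathbb R/\mathbb Z$, and let $N^\circ(f)$ count those in $(0,1)$. Thus $N^\circ\le N\le N^\circ+1$.

Put $v(t,y)=y-u(-t,y)/\theta$, with $u$ extended periodically. Then $v(t)$ is a profile for almost every $t$. The trace $v_0=v(0)$ is nondecreasing and $v_0'=\sigma_\theta$. Minimizing over the austenite by harmonic extension shows that $v$ minimizes
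$$E(v)=\int_0^L\big(\|\partial_tv\|_2^2+\hat\varepsilon N^\circ(v(t))\big)dt+\beta[v_0-\mathrm{id}]^2,$$
where, for periodic $g$,
$$[g]^2=2\pi\sum_k|k||\hat g_k|^2=\int_0^1K(\eta)\|D_\eta g\|_2^2\,d\eta,\qquad K(\eta)=\frac\pi{2\sin^2\pi\eta}.$$
By [CZ, Theorem 2.1], $E(v)=\theta^{-2}\min J\le C\max(\hat\varepsilon L,\hat\varepsilon^{2/3}L^{1/3})$. So $E(v)\le C$ uniformly in $\theta$.

Let $\bar E$ be $E$ with $N$ in place of $N^\circ$. Every competitor $\tilde v$ satisfies
$$\bar E(v)\le\bar E(\tilde v)+\hat\varepsilon\,\big|\{t:\tilde v(t)\ne v(t)\}\big|. \tag{11}$$
Since $\bar E$ is translation invariant, the translates of $v$ in $y$ have the same property.

### 5.1 Regularity of the trace

Fix $h\in(0,1]$. Put $w(t,y)=v(t,y+h)$, $g=w-v$ and $g_0=g(0)=D_hv_0$. Then $0\le g\le1$ and $\|\partial_yg(t)\|_1\le2$. For $\tau>0$ and $c\in(0,1)$ let
$$c_t=c(1+t/\tau),\qquad \psi=(g-c_t)_+ .$$
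Both $v+\psi=\max(v,w-c_t)$ and $w-\psi=\min(w,v+c_t)$ are admissible. Apply (11) to $v$ and to $w$ with these competitors, add the two inequalities, and integrate over $c\in(0,1)$. We compute the contributions.

*Elastic energy in the martensite.* The sum of the densities changes by
$$2\partial_t\psi\,(\partial_t\psi-\partial_tg)=-\frac{2c}\tau\,\partial_t\psi .$$
Its integral in $(t,y)$ is at most $(2c/\tau)\int(g_0-c)_+dy$. Integration in $c$ gives $\|g_0\|_3^3/(3\tau)$.

*Surface energy.* Fix $t$. For almost every $c$, each corner of $v(t)$ or $w(t)$ passes to exactly one of the two new profiles. Each point with $g=c_t$ creates two further corners. By the coarea formula,
$$\int_0^1\#\{y:g(t,y)=c_t\}\,dc\le\frac2{1+t/\tau}.$$
Moreover $\psi(t)=0$ unless $c<(1+t/\tau)^{-1}$. So the new corners and the error terms in (11) together contribute at most $C\tau\log(1+L/\tau)$.

*Austenite energy.* The change is
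$$-2\beta\int_0^1K(\eta)\int_0^1D_\eta\big(\min(g_0,c)\big)\,D_\eta\big((g_0-c)_+\big)\,dy\,d\eta .$$
Let $a\le b$ be the two values $g_0(y)$ and $g_0(y+\eta)$. The product of increments is $(c-a)_+(b-c)_+$, whose integral in $c$ is $(b-a)^3/6$.

Combining the three contributions,
$$\beta\int_0^1K(\eta)\|D_\eta g_0\|_3^3\,d\eta\le\frac1\tau\|g_0\|_3^3+C\tau\log(1+L/\tau). \tag{12}$$

Write $\Omega(h)=\|D_hv_0\|_3$. Let $h\le1/64$ and $\rho=64h$. The local average
$$\bar g(y)=\frac1\rho\int_0^\rho g_0(y+\eta)\,d\eta=\frac1\rho\int_0^hD_\rho v_0(y+\eta)\,d\eta$$
satisfies $\|\bar g\|_3\le\Omega(\rho)/64$. Jensen's inequality, the bound $K(\eta)\ge1/(2\pi\eta^2)$ and (12) give
$$\|g_0-\bar g\|_3^3\le C\frac\rho\tau\,\Omega(h)^3+C\rho\tau\log(1+L/\tau).$$
Take $\tau$ to be a large fixed multiple of $\rho$, so that the first term is at most $(\Omega(h)/2)^3$. Then
$$\Omega(h)\le\tfrac1{32}\Omega(64h)+Ch^{2/3}\ell(h)^{1/3}.$$
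The ratio $R(h)=\Omega(h)h^{-2/3}\ell(h)^{-1/3}$ therefore satisfies $R(h)\le\frac12R(64h)+C$. Since $R\le16$ on $[1/64,1]$, it is bounded. This proves the first estimate in (1).

Since $\|D_hv_0\|_1=h$, the Cauchy–Schwarz inequality also gives
$$\|D_hv_0\|_2^2\le Ch^{3/2}\ell(h)^{1/2}. \tag{13}$$

### 5.2 Energy near the interface

Because $E(v)\le C$, it suffices to treat small $t$. Choose $t_1\in(t,2t)$ such that $f=v(t_1)$ is a profile with $N(f)\le C/t$. Put $r=1/\lceil t^{-4}\rceil$, and let $\tilde f$ be the piecewise affine interpolant of $f$ on $r\mathbb Z$.

*A thin layer joining $f$ to $\tilde f$.* On each interval $[p,p']$ of the grid $2^{-j}r\mathbb Z$, define
$$S_j(y)=\min\{\tilde f(p)+(y-p)/\theta,\ \tilde f(p')\}.$$
These are profiles, and
$$f\le S_0\le f+1,\qquad \tilde f\le S_{j+1}\le S_j\le\tilde f+2^{-j}.$$
They agree with $f$ on every cell of $r\mathbb Z$ on which $f$ is affine. So they differ from $f$ only on a fixed set of measure at most $rN(f)$, and $N(S_j)\le C2^jN(f)$.

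Two profiles with $f_1\le f_2\le f_1+m$ are joined by the family $\max(f_1,f_2-c)$, $0\le c\le m$. Each member has at most $2N(f_1)+2N(f_2)$ corners. Varying $c$ at constant speed, join $f$ to $S_0$ over a length $t^2$, and join $S_j$ to $S_{j+1}$ over a length $3^{-j}t^2$. This gives an admissible layer of thickness $\frac52t^2\le t$ with traces $f$ and $\tilde f$. Its energy is at most
$$CN(f)\sum_j\Big(\frac{r\,4^{-j}}{3^{-j}t^2}+2^j3^{-j}t^2\Big)\le Ct .$$

Replace $v|_{(0,t_1)}$ by this layer, with trace $\tilde f$ at the austenite. Restore the total length $L$ by inserting a stretch independent of $t$ at a slice in $(L/2,L)$ with $N\le C$. This costs at most $Ct$. Minimality gives
$$I_\theta(t_1)\le2\beta\int_0^{1/2}K(h)\big(\|D_h\tilde f\|_2^2-\|D_hv_0\|_2^2\big)dh+Ct. \tag{14}$$
Here we used $\|D_h(\tilde f-\mathrm{id})\|_2^2=\|D_h\tilde f\|_2^2-h^2$, and the same identity for $v_0$.

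*The boundary term.* Put $\ell=\ell(t)$ and $\delta=\|\tilde f-v_0\|_2$. Since $\|\tilde f-f\|_2^2\le r$ and $\|f-v_0\|_2^2\le t_1I_\theta(t_1)$,
$$\delta^2\le2r+4tI_\theta(t_1).$$
For $\rho\in[t,1/2]$ set $X=\sqrt{\rho\ell}+\delta^2/\rho$. We split the integral in (14) into three ranges, using $K(h)\le Ch^{-2}$.

- For $h\ge\rho$, the bracket is at most $4\delta\|D_hv_0\|_2+4\delta^2$. By (13), this range contributes at most $C(\delta\rho^{-1/4}\ell^{1/4}+\delta^2/\rho)\le CX$.
- For $t^5\le h\le\rho$, monotonicity gives $(D_\rho\tilde f)^2\ge\sum_{0\le i<\lfloor\rho/h\rfloor}(D_h\tilde f(\cdot+ih))^2$. Hence $\|D_h\tilde f\|_2^2\le(2h/\rho)\|D_\rho\tilde f\|_2^2\le ChX$. This range contributes at most $C\ell X$.
- For $h\le t^5$, the bound $0\le\tilde f'\le1/r$ gives $\|D_h\tilde f\|_2^2\le h^2/r$. This range contributes at most $Ct$.

Thus, for some $C_2\ge1$,
$$I_\theta(t_1)\le C_2\,\ell\Big(\sqrt{\rho\ell}+\frac t\rho I_\theta(t_1)\Big)+Ct .$$
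Choose $\rho=2C_2t\ell$, which is at most $1/2$ for small $t$. Then $I_\theta(t)\le I_\theta(t_1)\le C\sqrt t\,\ell^2$. This completes the proof of (1).

### 5.3 The dimension

Let $v_n$ be the minimizers for $\theta_n$. After adding constants, their traces converge in $L^2_{\rm loc}$ to a distribution function $W$ of $\sigma$. Put
$$I_*(t)=\liminf_nI_{\theta_n}(t),\qquad G_\alpha=\Big\{x:\sup_{r>0}r^{-\alpha}\sigma(B_r(x))<\infty\Big\}\quad(0<\alpha<1).$$
Passing to the limit in (13) gives, for $r\le1/4$,
$$\int\sigma(B_r(x))\,d\sigma(x)\le r^{-1}\|D_{2r}W\|_2^2\le C\sqrt{r\ell(r)} .$$
Multiply by $r^{-\alpha}$ and sum over dyadic $r$. We obtain
$$\sigma(G_\alpha)=1\qquad\text{for }\alpha<1/2. \tag{15}$$

We claim that, for small $t$ and with $c>0$ now depending also on $\sigma$ and $\alpha$,
$$\sigma(G_\alpha)>0\quad\Longrightarrow\quad I_*(t)\ge c\,t^{1/(1+2\alpha)}. \tag{16}$$

To prove this, choose $t_n\in(0,t)$ with $N^\circ(v_n(t_n))\le I_{\theta_n}(t)/(\hat\varepsilon t)$. We also have $\|v_n(t_n)-v_n(0)\|_2^2\le tI_{\theta_n}(t)$. The rising parts of $v_n(t_n)$ have total length $\theta_n\to0$. So a subsequence converges in $L^2(0,1)$ to a step function $S$, constant on intervals $J_1,\dots,J_N$, with
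$$N\le CI_*(t)/t,\qquad\|S-W\|_2^2\le tI_*(t).$$

If $\sigma(G_\alpha)>0$, some nonzero restriction $\sigma'$ of $\sigma$ satisfies $\sigma'(J)\le C'|J|^\alpha$ for all intervals $J$. Put $m_i=\sigma'(J_i)$, and divide $J_i$ into three intervals of equal $\sigma'$-mass. The outer two have length at least $cm_i^{1/\alpha}$, and the values of $W$ on them differ by at least $m_i/3$. So $|S-W|\ge m_i/6$ on one of them. By convexity,
$$tI_*(t)\ge c\sum_im_i^{2+1/\alpha}\ge cN^{-1-1/\alpha}\ge c\,\big(t/I_*(t)\big)^{1+1/\alpha}.$$
This proves (16).

For $\alpha>1/2$, the conclusion of (16) contradicts (1) as $t\to0$, so $\sigma(G_\alpha)=0$. Together with (15), this shows that
$$\liminf_{r\to0}\frac{\log\sigma(B_r(x))}{\log r}=\frac12\qquad\text{for }\sigma\text{-almost every }x .$$
By the standard characterization of Hausdorff dimension through lower local dimension [F, Chapter 10], $\dim\sigma=1/2$.

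Finally, (15) and (16) with $\alpha\uparrow1/2$, combined with (1), give $I_*(t)=t^{1/2+o(1)}$. ∎
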